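\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\kp}{\kappa^\phi}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\Was}{\mathbf W_2}
\newcommand{\diam}{\operatorname{diam}}

\title{Long-Time Behavior of Hele-Shaw Drops with Surface Tension in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one-phase Hele-Shaw flow of a planar drop driven by a possibly anisotropic surface tension. We prove that every global smooth solution converges exponentially to a Wulff shape, with no condition on the initial drop. In particular, a drop cannot pinch off in infinite time. In the isotropic case, any singularity must occur before a time proportional to the area times the isoperimetric deficit. The main step is a sharp quantitative Alexandrov theorem in which the curvature is controlled only through the $L^1$ norm of the pressure gradient inside the drop. Its proof uses the Cahn-Hoffman map, following an idea of Kim and Kwon, and needs no bound on the perimeter or the topology. We also show that every flat flow approaches the set of disjoint unions of Wulff shapes.
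\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-time dynamics of a drop of viscous fluid confined between two parallel plates. The drop occupies a bounded open set $\Om_t\subset\R^2$ and moves according to
\begin{equation}\label{HS}
\Delta p=0\ \text{ in }\Om_t,\qquad p=\kp\ \text{ on }\pa\Om_t,\qquad V=-\pa_\nu p\ \text{ on }\pa\Om_t .
\end{equation}
Here $p$ is the pressure, $\nu$ the outer normal, and $V$ the normal velocity. The anisotropic curvature $\kp$ is the first variation of the surface energy
\[
P_\phi(\Om)=\int_{\pa\Om}\phi(\nu)\,ds,
\]
where $\phi$ is a smooth, uniformly elliptic norm. The classical problem corresponds to $\phi=|\cdot|$, and is also known as the one-phase Mullins-Sekerka flow.

The area and the barycenter of each component are conserved, and
\begin{equation}\label{energy}
\frac{d}{dt}P_\phi(\Om_t)=-D(t),\qquad D(t):=\int_{\Om_t}|\nabla p|^2\,dx .
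\end{equation}
In fact \eqref{HS} is the gradient flow of $P_\phi$ for the Wasserstein distance \cite{Otto,CL}. Let $W$ denote the Wulff shape of $\phi$ and $W(b,r):=b+rW$. Every union of Wulff shapes with disjoint closures is stationary, whatever the radii. Our goal is to decide whether the flow must approach such a state.

\subsection{Long-time behavior of the evolution}
In the isotropic case, smooth solutions exist for a short time \cite{DR,ES}. They exist for all time and converge to a disk if the initial drop is close to one \cite{CP,Pro,MW}. Far from a disk, the drop may develop thin necks. In a forced lubrication model for such a neck, pinch-off is expected to take infinite time \cite{CDG}, and it is proved in \cite{CENV} to occur in finite or infinite time. Computations for the full problem \cite{Alm} indicate pinch-off in finite time. To our knowledge, it has remained open whether a solution of \eqref{HS} can stay smooth forever without becoming round.

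For other volume-preserving flows, convergence from arbitrary data has been derived from quantitative versions of Alexandrov's theorem. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} did this for the area-preserving curvature flow and the two-phase Mullins-Sekerka flow in the plane. Kim and Kwon \cite{KK} treated the anisotropic curvature flow. See also \cite{ADK,JN,JMOS,Kim}. The one-phase flow is proposed as a further problem in \cite[Section 1.1]{JMPS}.

Our first theorem settles the question for smooth solutions. The components of a solution evolve independently, so we state it for a connected drop. We write $\xi=\nabla\phi$ for the Cahn-Hoffman map, and note that $\xi(\nu)=(x-b)/r$ on $\pa W(b,r)$.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there exist $K=K(\phi,\eta)$ and $c=c(\phi)>0$ with the following property. Let $\{\Om_t\}_{0\le t<T}$ be a smooth solution of \eqref{HS}, where $\Om_0$ is bounded and connected, with area $r^2|W|$ and barycenter $b$. Set
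\[
T_0:=Kr^2\big(P_\phi(\Om_0)-P_\phi(rW)\big).
\]
If $T>T_0$, then $\Om_0$ is simply connected. Moreover, for all $t\in[T_0,T)$ the set $\Om_t$ is star-shaped with respect to $b$, and
\begin{equation}\label{decay}
\sup_{\pa\Om_t}\Big|\xi(\nu)-\frac{x-b}{r}\Big|+r^{1/2}\Big\|\kp-\frac1r\Big\|_{L^2(\pa\Om_t)}\le\eta\,e^{-c(t-T_0)/r^3}.
\end{equation}
In particular, if $T=\infty$, then $\Om_t$ converges to $W(b,r)$ exponentially fast in $C^1$.
\end{theorem}

Thus no neck and no self-contact can form after time $T_0$, and a drop with a hole cannot remain smooth beyond $T_0$. In the isotropic case, we combine this with the known stability of the disk.

\begin{corollary}\label{cor:main}
Let $\phi=|\cdot|$. There is an absolute constant $K$ such that the maximal smooth solution starting from any smooth, bounded, connected $\Om_0$ satisfies one of the following:
\begin{enumerate}
\item its lifespan is at most $K|\Om_0|\big(P(\Om_0)-2\sqrt{\pi|\Om_0|}\,\big)$;
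\item it is global and converges exponentially to a disk.
\end{enumerate}
\end{corollary}

Both statements follow from a geometric estimate.

\begin{theorem}[Quantitative Alexandrov Theorem]\label{thm:QAT}
There exist $\eps_0,C>0$, depending only on $\phi$, such that the following holds. Let $\Om\subset\R^2$ be a bounded, connected open set of class $C^2$, with area $r^2|W|$ and barycenter $b$. Suppose $p$ is Lipschitz on $\overline\Om$, equals $\kp$ on $\pa\Om$, and satisfies
\[
\eps:=\int_\Om|\nabla p|\,dx\le\eps_0 .
\]
Then $\Om$ is star-shaped with respect to $b$, and
\begin{gather}
\sup_{\pa\Om}\Big|\xi(\nu)-\frac{x-b}{r}\Big|+\int_{\pa\Om}\Big|\kp-\frac1r\Big|\,ds\le C\eps,\label{QAT1}\\
W(b,(1-C\eps)r)\subset\Om\subset W(b,(1+C\eps)r),\label{QAT2}\\
P_\phi(\Om)-P_\phi(rW)\le Cr\eps^2.\label{QAT3}
\end{gather}
\end{theorem}

The quantity $\eps$ is scale invariant, and small smooth perturbations of $W$ show that the exponents are optimal. Since $\eps^2\le|\Om|\int_\Om|\nabla p|^2$, every bounded connected $C^2$ set satisfies the {\L}ojasiewicz inequality
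\begin{equation}\label{Loj}
\min\Big\{1,\frac{P_\phi(\Om)-P_\phi(rW)}{r}\Big\}\le Cr^2\int_\Om|\nabla p|^2\,dx .
\end{equation}

The planar theorems of \cite{JMPS,KK} assume a perimeter bound and that the curvature is close to a constant in $L^2(\pa\Om)$. For the two-phase flow, this closeness comes from a trace inequality for a potential defined on both sides of the interface. In \eqref{HS} the pressure lives only in $\Om$, and the trace inequality degenerates on thin necks and films. So the hypothesis of \cite{JMPS,KK} is not available. Here it is a conclusion.

We take from \cite{KK} the idea of reading the geometry of a curve from its Cahn-Hoffman vector, through the identity $d\xi=\kp dx$. It is used twice. First, it turns the circulation of $p\,dx$ along a closed curve into a balance of forces, similar to the balancing formula for surfaces of constant mean curvature \cite{KKS}. A suitable curve through the holes of $\Om$ then yields a disk in $\Om$ whose radius is at least comparable to the reciprocal of its mean pressure. Second, we show that the boundary seen from this disk casts no shadows. We can then integrate the identity along the boundary as in \cite{KK}, and the curve closes up.

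\subsection{The Flat Flow}
To continue the evolution through topological changes, we use the scheme of Otto \cite{Otto} and Chambolle and Laux \cite{CL}. Let $\Was$ be the quadratic Wasserstein distance between sets of equal area. Given a bounded set $E_0$ of finite perimeter and area $m$, put $E^h_0=E_0$, and let $E^h_k$ minimize
\begin{equation}\label{JKO}
P_\phi(E)+\frac1{2h}\Was^2(E,E^h_{k-1})\qquad\text{among sets with }|E|=m.
\end{equation}
Write $E^h(t)=E^h_{\lfloor t/h\rfloor}$. A \emph{flat flow} is a family $E(t)$ such that $E^{h_n}(t)\to E(t)$ in $L^1$ for all $t\ge0$, for some sequence $h_n\to0$. Let $M=P_\phi(E_0)$, and let $d(E)$ be the infimum of $|E\Delta F|$ over finite disjoint unions $F$ of Wulff shapes with $P_\phi(F)\le M$.

\begin{theorem}\label{thm:flat}
Every flat flow has the following properties.
\begin{enumerate}
\item We have $\int_0^\infty d(E(t))^2dt\le C(\phi)m^3M$, and $d(E(t))\to0$ as $t\to\infty$. Every $L^1_{loc}$ limit of translates of $E(t_j)$, with $t_j\to\infty$, is a disjoint union of at most countably many Wulff shapes.
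\item If there is $t_1$ such that $E^{h_n}(t)$ is connected for all $n$ and all $t\ge t_1$, then $E(t)$ converges exponentially in $L^1$ to a single Wulff shape.
\end{enumerate}
\end{theorem}

For flat flows this answers the question of \cite{JMPS} only in part. We identify the possible limits, but we do not prove that the limit is unique when the drop breaks up. We also do not address whether smooth solutions actually become singular.

\subsection{Outline of the Paper}
Section 2 fixes notation and records two trace inequalities. Theorem \ref{thm:QAT} is proved in Section 3. Section 4 contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}, and Section 5 treats the flat flow.

\section{Preliminaries}

\subsection{Notations}
The constants $C,c>0$ depend only on $\phi$ unless stated otherwise, and may change from line to line. We identify $\R^2$ with $\mathbb C$. On $\pa\Om$ the unit tangent is $\tau=i\nu$, the arclength is $s$, and the Euclidean curvature $\kappa$ is defined by $\nu_s=\kappa\tau$.

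\subsection{Anisotropic perimeter and curvature}
Set $\gamma(\theta)=\phi(e^{i\theta})$ and $\beta=\gamma+\gamma''$. Ellipticity means that $\beta>0$. The Wulff shape is $W=\{\phi^\circ<1\}$, where $\phi^\circ$ is the dual norm. It is smooth, uniformly convex and centrally symmetric. The point $\xi(\nu)$ is the unique point of $\pa W$ with outer normal $\nu$, and $\xi(\nu)\cdot\nu=\phi(\nu)$.

If $\nu=e^{i\theta}$, then $\kp=\beta(\theta)\kappa$ and $\pa_\theta\xi=\beta\tau$. Hence, along any $C^2$ boundary,
\begin{equation}\label{CH}
d\,\xi(\nu)=\kp\,dx .
\end{equation}
In particular $\oint\kp dx=0$ on every closed boundary curve. We also use the Wulff inequality $P_\phi(E)\ge2\sqrt{|W||E|}$ and the anisotropic Gauss-Bonnet identity \cite[Section 3]{KK}
\begin{equation}\label{GB}
\int_0^{2\pi}\gamma\beta\,d\theta=P_\phi(W)=2|W| .
\end{equation}

\begin{lemma}\label{lem:trace}
The following hold with an absolute constant $C$, for Lipschitz functions $q$.
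\begin{enumerate}
\item Let $B$ be a disk of radius $\rho$, let $x$ be at distance $2\rho$ from its center, and let $\mathcal K$ be the convex hull of $\overline B\cup\{x\}$. If $\bar q$ is the mean of $q$ over $B$, then $\int_S|q-\bar q|\,ds\le C\int_{\mathcal K}|\nabla q|$ for every segment $S\subset\mathcal K$.
\item Let $U=\{\varrho e^{i\theta}:0\le\varrho<\rho(\theta)\}$ with $\rho\ge1$ continuous. If $\bar q$ is the mean of $q$ over $B_1$, then $\int_0^{2\pi}|q(\rho(\theta)e^{i\theta})-\bar q|\,d\theta\le C\int_U|\nabla q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), scale to $\rho=1$. By the Poincar\'e inequality and reflection across $\pa\mathcal K$, the function $q-\bar q$ has a compactly supported Lipschitz extension $\tilde q$ with $\|\nabla\tilde q\|_{L^1(\R^2)}\le C\|\nabla q\|_{L^1(\mathcal K)}$. The integral of $|\tilde q|$ over any line is at most $\|\nabla\tilde q\|_{L^1(\R^2)}$.

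For (2), integrate $|q(\rho e^{i\theta})-q(e^{i\theta})|\le\int_1^{\rho}|\nabla q|\,\varrho\,d\varrho$ in $\theta$, and add the trace inequality on $B_1$.
\end{proof}

\section{Quantitative Alexandrov Theorem}

Throughout this section $\Om$, $p$ and $\eps$ are as in Theorem \ref{thm:QAT}. We begin with the balance of forces.

\begin{lemma}\label{lem:force}
For every piecewise $C^1$ Jordan curve $\mathcal C\subset\overline\Om$, we have $\big|\oint_{\mathcal C}p\,dx_1\big|\le\eps$.
\end{lemma}

\begin{proof}
Extend $p$ to a Lipschitz function on $\R^2$, and let $A$ be the region enclosed by $\mathcal C$. The unbounded component of $\R^2\setminus\overline\Om$ does not meet $A$. Each bounded component $H$ is contained in $A$ or disjoint from it, and by \eqref{CH},
\[
\int_H\pa_2p\,dx=\pm\oint_{\pa H}\kp\,dx_1=0 .
\]
Green's formula gives $|\oint_{\mathcal C}p\,dx_1|=|\int_{A\cap\Om}\pa_2p\,dx|\le\eps$.
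\end{proof}

Next we locate a part of the drop which is thick compared with the reciprocal of the pressure.

\begin{proposition}\label{prop:disk}
There is $c_1=c_1(\phi)>0$ such that, if $\eps_0$ is small, then $\Om$ contains an open disk $B$ whose closure meets $\pa\Om$, and whose radius $\rho$ and mean pressure $\bar p=|B|^{-1}\int_Bp$ satisfy $\rho\bar p\ge c_1$.
\end{proposition}

\begin{proof}
Let $x\in\pa\Om$ be any point with $\nu(x)=e_1$. For small $\sigma>0$ the closed disk $\overline B_\sigma(x-2\sigma e_1)$ lies in $\Om$. Let $\rho>0$ be the first value of $\sigma$ for which this disk meets $\pa\Om$, and let $y$ be a contact point. Then $y=x-2\rho e_1+\rho\nu(y)$.

The function $\sigma\mapsto|y-x+2\sigma e_1|^2-\sigma^2$ is positive for $\sigma<\rho$ and vanishes at $\rho$. Its derivative at $\rho$ is therefore nonpositive, which gives
\begin{equation}\label{contact}
\nu(y)\cdot e_1\le\tfrac12,\qquad 0<(x-y)\cdot e_1\le3\rho .
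\end{equation}
The convex hull of $x$ and the last disk is the union of $\{x\}$ and the disks with $\sigma\le\rho$. So it lies in $\overline\Om$, and the open segment from $x$ to $y$ lies in $\Om$.

Let $\bar p$ be the mean of $p$ over $B_\rho(x-2\rho e_1)$, and define
\[
\lambda:=\big(\xi(e_1)-\xi(\nu(y))\big)\cdot e_1+\int_x^yp\,dx_1,
\]
where the integral is along the segment. Since $W$ is strictly convex,
\[
c_0:=\min\big\{(\xi(e_1)-\xi(\nu))\cdot e_1:\ |\nu|=1,\ \nu\cdot e_1\le\tfrac12\big\}>0 .
\]
Lemma \ref{lem:trace}(1) then yields
\begin{equation}\label{lambda}
\lambda\ge c_0-\bar p\,(x-y)\cdot e_1-C\eps .
\end{equation}

We now iterate this construction. Let $\Gamma_0$ be the outer component of $\pa\Om$, and let $x^1\in\Gamma_0$ be a rightmost point of $\overline\Om$. Given $x^j$ with $\nu(x^j)=e_1$, construct $y^j,\rho_j,\bar p_j,\lambda_j$ as above. If $y^j\in\Gamma_0$, we stop. Otherwise $y^j$ lies on the boundary $\Gamma_j$ of a hole, and we let $x^{j+1}$ be a leftmost point of $\Gamma_j$. The outer normal of $\Om$ at $x^{j+1}$ is again $e_1$, and
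\[
x^{j+1}\cdot e_1\le y^j\cdot e_1<x^j\cdot e_1 .
\]
It follows that $y^j$ lies strictly to the left of $\Gamma_1,\dots,\Gamma_{j-1}$. Thus no hole is visited twice, and the process stops at some step $n$. It also follows that the open segments from $x^j$ to $y^j$ are pairwise disjoint.

Join $y^j$ to $x^{j+1}$ by an arc of $\Gamma_j$ for $j<n$, and join $y^n$ to $x^1$ by an arc of $\Gamma_0$. These arcs and the segments form a Jordan curve $\mathcal C\subset\overline\Om$. By \eqref{CH}, the integral of $p\,dx_1$ over the arc starting at $y^j$ equals $(\xi(e_1)-\xi(\nu(y^j)))\cdot e_1$. Hence, by Lemma \ref{lem:force},
\[
\sum_{j=1}^n\lambda_j=\oint_{\mathcal C}p\,dx_1\le\eps .
\]
So $\lambda_j\le\eps$ for some $j$. For this $j$ and small $\eps_0$, \eqref{lambda} and \eqref{contact} give $\rho_j\bar p_j\ge c_0/4=:c_1$.
\end{proof}

The next proposition shows that the whole boundary is visible from this disk.

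\begin{proposition}\label{prop:star}
Suppose $B_1\subset\Om$, $y_0\in\pa B_1\cap\pa\Om$, and the mean $\bar p$ of $p$ over $B_1$ is at least $c_1$. If $\eps_0$ is small, then $\Om\subset B_C$, the curve $\pa\Om$ is connected and has length at most $C$, and
\begin{equation}\label{L1curv}
\int_{\pa\Om}|\kp-\bar p|\,ds\le C\eps .
\end{equation}
\end{proposition}

\begin{proof}
Fix $R:=2+(1+\diam W)/c_1$. For $\theta\in\R/2\pi\mathbb Z$, define
\begin{equation}\label{envelope}
u(\theta):=\max\Big\{\frac1R,\ \max_{y\in\pa\Om}\Big(\frac1{|y|}-4\operatorname{dist}(\theta,\arg y)\Big)\Big\},\qquad X(\theta):=\frac{e^{i\theta}}{u(\theta)} .
\end{equation}
The function $u$ is $4$-Lipschitz, and $1/R\le u\le1$. Every $y\in\pa\Om$ satisfies $|y|\ge1/u(\arg y)$. So the region $U=\{\varrho e^{i\theta}:0\le\varrho<1/u(\theta)\}$ is contained in $\Om$. By Lemma \ref{lem:trace}(2),
\begin{equation}\label{tracep}
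\int_0^{2\pi}|p(X(\theta))-\bar p|\,d\theta\le C\eps .
\end{equation}

\emph{Step 1: $u$ is almost convex.} Let $\mu(\theta)=C_1|p(X(\theta))-\bar p|$, with $C_1=C_1(\phi)$ large. We claim that at each $\theta$ there is a $C^2$ function $v$ which touches $u$ locally from below and satisfies $v''(\theta)\ge-1-\mu(\theta)$.

Suppose first that $X(\theta)\notin\pa\Om$. Then the maximum in \eqref{envelope} is attained either by $1/R$ or by some $y$ with $0<\operatorname{dist}(\theta,\arg y)<1/4$. We can take $v$ constant in the first case, and affine with slope $\pm4$ in the second.

Suppose now that $X(\theta)\in\pa\Om$. Parametrize $\pa\Om$ near this point by arclength as $e^{i\alpha(s)}/w(s)$, with $\alpha(0)=\theta$. For small $s$ of either sign,
\[
w(s)\le u(\alpha(s))\le w(0)+4|\alpha(s)-\alpha(0)| .
\]
Thus $|w'(0)|\le4|\alpha'(0)|$, and in particular $\alpha'(0)\ne0$. So $\pa\Om$ is locally a polar graph $e^{i\alpha}/v(\alpha)$, where $v$ touches $u$ from below and $|v'(\theta)|\le4$. Since $U\subset\Om$, the set $\Om$ lies on the side of the origin, and therefore
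\[
v''+v=\kappa\,v^{-3}(v^2+v'^2)^{3/2}.
\]
Because $\bar p>0$, we have $\kappa=p/\beta\ge-C|p-\bar p|$ at $X(\theta)$. The claim follows from $1/R\le v(\theta)\le1$.

Lift $u$ to $\R$ and let $g''=1+\mu$. At every point, $u+g$ is touched from below by a function with nonnegative second derivative at that point. Hence $u+g$ is convex. Indeed, for $\delta>0$ the sum of $u+g+\delta\theta^2$ and an affine function can have no local maximum.

\emph{Step 2: there are no shadows.} By Step 1 and \eqref{tracep},
\[
u'(\theta+\sigma)\ge u'(\theta)-\sigma-C\eps\qquad\text{for a.e. }\theta\text{ and a.e. }\sigma\in(0,1).
\]
Integrating in $\sigma$ and using $0<u\le1$, we get $u'(\theta)\le\frac32+C\eps$. The same argument in the opposite direction gives $u'(\theta)\ge-\frac32-C\eps$. So $u$ is $2$-Lipschitz if $\eps_0$ is small, and it cannot be touched from below by a function of slope $\pm4$. By the first case of Step 1,
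\begin{equation}\label{noshadow}
u(\theta)>1/R\quad\Longrightarrow\quad X(\theta)\in\pa\Om .
\end{equation}

\emph{Step 3: the curve closes up.} Let $J$ be the component of $\{u>1/R\}$ containing $\arg y_0$, where $u=1$. By \eqref{noshadow}, $X|_J$ is a Lipschitz path in $\pa\Om$, with $|X'|\le C$. Along this path, \eqref{CH} reads
\[
d\big(\xi(\nu)-\bar pX\big)=(p-\bar p)\,dX .
\]
By \eqref{tracep}, the oscillation of $\xi(\nu)-\bar pX$ on $J$ is at most $C\eps\le1$. Since $\xi(\nu)\in\pa W$, we obtain $\bar p\,|X-y_0|\le1+\diam W$. Hence $|X|\le R-1$ on $J$.

This shows that $J$ is both open and closed, so it is the whole circle. Then $\pa U\subset\pa\Om$, and $U=\Om$ because $\Om$ is connected. The conclusions follow from $|X|\le R$, $|X'|\le C$ and \eqref{tracep}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:QAT}:}

\medskip
The statement is invariant under translations and dilations. By Proposition \ref{prop:disk}, we may thus assume the hypotheses of Proposition \ref{prop:star}. In particular $1/C\le r\le C$.

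By \eqref{CH} and \eqref{L1curv}, there is a point $x_*$ such that
\[
|\xi(\nu)-\bar p\,(x-x_*)|\le C\eps\qquad\text{on }\pa\Om .
\]
Taking the scalar product with $\nu$ gives $(x-x_*)\cdot\nu>0$, so $\Om$ is star-shaped with respect to $x_*$. Applying $\phi^\circ$ gives $|\bar p\,\phi^\circ(x-x_*)-1|\le C\eps$ on $\pa\Om$. Therefore
\[
W\big(x_*,(1-C\eps)/\bar p\big)\subset\Om\subset W\big(x_*,(1+C\eps)/\bar p\big).
\]
Comparing areas and barycenters, we find $|r\bar p-1|+|b-x_*|\le C\eps$. This proves \eqref{QAT1} and \eqref{QAT2}. It also gives $(x-b)\cdot\nu>0$, so $\Om$ is star-shaped with respect to $b$.

For \eqref{QAT3} we use a radial calibration, as in \cite{FJ}. Translate so that $b=0$, and let $Y(x)=x/\phi^\circ(x)\in\pa W$. By \eqref{QAT1}, $|Y-\xi(\nu)|\le C\eps$ on $\pa\Om$. The curve $\pa W$ has bounded curvature and normal $\nu$ at $\xi(\nu)$, so
\[
\phi(\nu)-Y\cdot\nu=(\xi(\nu)-Y)\cdot\nu\le C\eps^2 .
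\]
Since $\operatorname{div}Y=1/\phi^\circ$ and $|\Om|=|rW|$, we conclude that
\[
P_\phi(\Om)\le\int_\Om\frac{dx}{\phi^\circ}+C\eps^2\le\int_{rW}\frac{dx}{\phi^\circ}+C\eps^2=P_\phi(rW)+C\eps^2 .
\]
\hfill$\Box$

\section{Long-term Convergence}

By Theorem \ref{thm:QAT}, the drop is close to a Wulff shape whenever the dissipation is small. It remains to show that small dissipation persists. For this we differentiate $D$ in time, as is done near stable critical sets of the two-phase flow in \cite{AFJM}.

Rescaling space by $r$ and time by $r^3$, we assume in this section that $r=1$ and $b=0$. Suppose $D=D(t)$ is small, and write $\Om=\Om_t$. Then $\eps\le C\sqrt D$ and Theorem \ref{thm:QAT} applies. Thus $x\cdot\nu\ge c$ and $c\le|x|\le C$ on $\pa\Om$. So $\Om$ is a uniformly bi-Lipschitz image of a disk, and the trace and Poincar\'e inequalities hold with uniform constants. Together with \eqref{QAT1}, they give
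\begin{equation}\label{close}
\sup_{\pa\Om}|\xi(\nu)-x|+\|\kp-1\|_{L^2(\pa\Om)}\le C\sqrt D .
\end{equation}

\begin{lemma}\label{lem:coercive}
If $D$ is small enough, then every $f\in H^1(\pa\Om)$ with $\int f\,ds=0$ and $\int xf\,ds=0$ satisfies
\[
Q(f):=\int_{\pa\Om}\beta\,(f_s^2-\kappa^2f^2)\,ds\ge c\|f\|_{H^1(\pa\Om)}^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are sets $\Om_n$ with $D_n\to0$, and admissible functions $f_n$ with $\|f_n\|_{H^1}=1$ and $\limsup Q(f_n)\le0$. Parametrize $\pa\Om_n$ over $\pa W$ by radial projection. By \eqref{close}, the parametrizations converge to the identity in $C^1$, and the curvatures converge in $L^2$.

Along a subsequence, $f_n\to f$ uniformly and weakly in $H^1$. The limit satisfies both constraints on $\pa W$, and $Q(f)\le0$. Also $f\ne0$, since otherwise $\|\pa_sf_n\|_{L^2}\to0$, against the normalization.

On $\pa W$ we have $ds=\beta\,d\theta$ and $\kappa=1/\beta$, so $Q(f)=\int_0^{2\pi}(f_\theta^2-f^2)\,d\theta$. The associated bilinear form satisfies $Q(\gamma,f)=-\int f\beta\,d\theta=0$, and $Q(\gamma)=-2|W|$ by \eqref{GB}. Choose $a\in\R$ with $\int(f-a\gamma)\,d\theta=0$. By Wirtinger's inequality,
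\[
0\le Q(f-a\gamma)=Q(f)-2a^2|W|\le0 .
\]
Hence $a=0$ and $f=e\cdot\nu$ for some $e\in\R^2$. But then $0=\int_{\pa W}xf\,ds=|W|e$, so $f=0$. This is a contradiction.
\end{proof}

\begin{lemma}[Exponential Decay of the Dissipation]\label{lem:decay}
There is $\eta_0=\eta_0(\phi)>0$ such that $D'(t)\le-cD(t)$ whenever $D(t)\le\eta_0$.
\end{lemma}

\begin{proof}
Under normal motion, the angle of $\nu$ changes at the rate $-V_s$ and the length element at the rate $\kappa V$. So $\kp$ changes at the rate $-(\beta V_s)_s-\beta\kappa^2V$. By the boundary condition, this rate also equals $p_t+V\pa_\nu p=p_t-V^2$. Therefore
\begin{equation}\label{Dprime}
D'=\int_{\pa\Om}|\nabla p|^2V\,ds-2\int_{\pa\Om}p_tV\,ds=-2Q(V)+\int_{\pa\Om}(p_s^2-V^2)V\,ds .
\end{equation}
Since $p$ is harmonic, $\int V\,ds=0$, and $\int xV\,ds=-\int\kp\nu\,ds=0$ by \eqref{CH}. Thus Lemma \ref{lem:coercive} applies to $V$.

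It remains to bound the cubic term. The field $|\nabla p|^2x-2(x\cdot\nabla p)\nabla p$ is divergence free, which gives the Rellich identity
\[
\int_{\pa\Om}(p_s^2-V^2)\,x\cdot\nu\,ds=-2\int_{\pa\Om}(x\cdot\tau)\,p_sV\,ds .
\]
As $x\cdot\nu\ge c$, we deduce $\|p_s\|_{L^2}\le C\|V\|_{L^2}$. If $\tilde V$ is the $1$-homogeneous extension of $V$, then
\[
\|V\|_{L^2}^2=-\int_\Om\nabla p\cdot\nabla\tilde V\,dx\le C\sqrt D\,\|V\|_{H^1}.
\]
Using also $\|V\|_{L^\infty}\le C\|V\|_{H^1}$, we see that the last term in \eqref{Dprime} is at most $C\sqrt D\,\|V\|_{H^1}^2$. Hence $D'\le-c\|V\|_{H^1}^2$ if $\eta_0$ is small.

Finally, \eqref{close} gives $D=-\int(\kp-1)V\,ds\le C\sqrt D\,\|V\|_{L^2}$, so $D\le C\|V\|_{H^1}^2$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}:}

\medskip
Choose $\eta_1\le\eta_0$ so small that $C\sqrt{\eta_1}\le\eta$, with $C$ as in \eqref{close}, and put $K=1/\eta_1$. Let $\delta_0=P_\phi(\Om_0)-P_\phi(W)$, so that $T_0=\delta_0/\eta_1$. By \eqref{energy} and the Wulff inequality, $\int_0^TD\,dt\le\delta_0$. If $\delta_0=0$, then $D\equiv0$. In any case, since $T>T_0$, there is $t_0\in[0,T_0]$ with $D(t_0)\le\eta_1$.

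By Lemma \ref{lem:decay}, $D(t)\le\eta_1e^{-c(t-t_0)}$ for all $t\in[t_0,T)$. Now \eqref{decay} follows from \eqref{close}, and star-shapedness follows from Theorem \ref{thm:QAT}. A smooth solution is an isotopy, so $\Om_0$ is simply connected.
\hfill$\Box$

\medskip
\noindent\textbf{Proof of Corollary \ref{cor:main}:}

\medskip
We use the following consequence of the well-posedness and stability theorems of Matioc and Walker \cite{MW}. There is $\eta_2>0$ such that a drop with area $\pi$, barycenter $0$ and boundary $\{\rho(\theta)e^{i\theta}\}$, where $\|\rho-1\|_{H^2}\le\eta_2$, generates a unique solution which is global and smooth for positive times.

Suppose the lifespan exceeds the time $T_0$ of Theorem \ref{thm:main}. By \eqref{decay}, the radial function of $\Om_{T_0}$ satisfies $\|\rho-1\|_{C^1}\le C\eta$. The formula for the curvature in polar coordinates then gives $\|\rho''\|_{L^2}\le C\eta$. If $\eta$ is fixed small enough, the solution is therefore global, and it converges by \eqref{decay}.
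\hfill$\Box$

\section{The Flat Flow}

Minimizers of \eqref{JKO} exist by the direct method, since bounds on the perimeter and the second moment give compactness in $L^1$. We first check that Theorem \ref{thm:QAT} applies to their components.

\subsection{Elliptic regularity}

\begin{lemma}\label{lem:EL}
Let $F$ be bounded with $|F|=m$, and let $E$ minimize $P_\phi(E)+\frac1{2h}\Was^2(E,F)$ among sets of area $m$. Then $E$ is a bounded open set of class $C^2$, up to a null set, and it has the same barycenter as $F$. There is a Lipschitz function $p$ on $\overline E$ such that
\[
p=\kp\ \text{ on }\pa E,\qquad\int_E|\nabla p|^2\,dx=\frac{\Was^2(E,F)}{h^2}.
\]
\end{lemma}

\begin{proof}
By Brenier's theorem, the optimal map from $E$ to $F$ is $\nabla\psi$ with $\psi$ convex. Since $F$ is bounded, we may take $\psi$ Lipschitz on $\R^2$.

Suppose $|G|=m$ and $F\cup(G\setminus E)\subset B_R$. Keeping the optimal map on $G\cap E$ and rerouting the remaining mass, we get
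\[
\Was^2(G,F)\le\Was^2(E,F)+4R^2|G\setminus E| .
\]
Fix two small balls with disjoint closures, centered on the reduced boundary of $E$. A small change of area can be corrected inside either ball, at a proportional cost, by the flow of a fixed vector field \cite[Lemma 17.21]{Mag}. So for each large $R$ there are $\Lambda,\sigma_0>0$ such that
\begin{equation}\label{almostmin}
P_\phi(E)\le P_\phi(G)+\Lambda|E\Delta G|
\end{equation}
whenever $G\setminus E\subset B_R$, $|E\Delta G|\le\sigma_0$, and $E\Delta G$ misses one of the two balls.

Take $G=E\cap B_\varrho$ and set $a(\varrho)=|E\setminus B_\varrho|$. By \eqref{almostmin} and the isoperimetric inequality, $c\sqrt a\le-Ca'+\Lambda a$ for a.e. large $\varrho$. Hence $a$ vanishes for large $\varrho$, and $E$ is bounded. Now \eqref{almostmin} says that $E$ is a $(\Lambda,r_0)$-minimizer of $P_\phi$. In the plane such sets have $C^1$ boundary \cite{SSA,DM}, so $E$ has finitely many components, with disjoint closures.

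Let $\Om$ be a component and put $q=(\psi-|x|^2/2)/h$. Let $Z$ be a smooth compactly supported field which is divergence free near $\overline\Om$ and vanishes near the other components. Its flow $\Phi_\sigma$ satisfies
\[
\Was^2(\Phi_\sigma(E),F)\le\int_E|\Phi_\sigma-\nabla\psi|^2\,dx
\]
for small $\sigma$, with equality at $\sigma=0$. By minimality,
\begin{equation}\label{firstvar}
\frac{d}{d\sigma}\Big|_{\sigma=0}P_\phi(\Phi_\sigma(E))=\int_\Om Z\cdot\nabla q\,dx=\int_{\pa\Om}q\,Z\cdot\nu\,ds .
\end{equation}

In suitable coordinates, $\Om$ is locally the subgraph of a $C^1$ function $g$. For a test function $\zeta$, we can choose $Z=(0,\zeta'(x_1))$ near the graph by cutting off its stream function. Then \eqref{firstvar} gives $(\pa_1\phi(-g',1))'=q+\text{const}$ in distributions. By ellipticity, $g\in C^2$ and $\kp-q$ is locally constant on $\pa\Om$.

Next take $Z=(x-z)/|x-z|^2$ near $\overline\Om$, with $z$ in a hole of $\Om$. This shows that the constant is the same on the boundary of that hole and on the outer boundary. So on each component we may let $p$ be $q$ plus a constant.

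Since $h\nabla p=\nabla\psi-x$, the formula for $\int_E|\nabla p|^2$ follows. The barycenters agree because $\int_E\nabla p\,dx=\int_{\pa E}\kp\nu\,ds=0$.
\end{proof}

\subsection{Standard estimates}
By induction, Lemma \ref{lem:EL} applies to $E^h_k$ for all $k\ge1$. Let $D_k=\Was^2(E^h_k,E^h_{k-1})/h^2$. Comparison with $E^h_{k-1}$ in \eqref{JKO} gives
\begin{equation}\label{discrete}
P_\phi(E^h_k)+\tfrac h2D_k\le P_\phi(E^h_{k-1}),\qquad\text{so}\qquad h\sum_{k\ge1}D_k\le2M .
\end{equation}
Let $E,F$ have area $m$ and $\phi$-perimeter at most $M$. Mollifying at scale $\ell$ gives $|E\Delta F|\le C\ell M+C\sqrt m\,\Was(E,F)/\ell$. We optimize in $\ell$ and use the Cauchy-Schwarz inequality to obtain, for $j<k$,
\begin{equation}\label{holder}
|E^h_j\Delta E^h_k|\le C(\phi,m,M)\Big((k-j)h\cdot h\sum_{i=j+1}^kD_i\Big)^{1/4}.
\end{equation}
In particular flat flows exist, and they are uniformly H\"older continuous in $L^1$.

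\subsection{Proof of Theorem \ref{thm:flat}}
We claim that for $k\ge1$,
\begin{equation}\label{dk}
d(E^h_k)^2\le Cm^3D_k .
\end{equation}
If $mD_k>\eps_0^2$, this follows from $d\le m$. Otherwise, let $\Om_i$ be the components of $E^h_k$ and $\eps_i=\int_{\Om_i}|\nabla p|$. Then $\sum_i\eps_i\le\sqrt{mD_k}\le\eps_0$.

By \eqref{QAT2}, each $\Om_i$ contains a Wulff shape $F_i$ with $|\Om_i\setminus F_i|\le C\eps_i|\Om_i|$. The $F_i$ are disjoint, and $\sum_iP_\phi(F_i)\le P_\phi(E^h_k)\le M$ by the Wulff inequality. This proves \eqref{dk}.

The function $d$ is $1$-Lipschitz in $L^1$. So \eqref{dk}, \eqref{discrete} and Fatou's lemma give the integral bound in (1). Since $t\mapsto d(E(t))$ is uniformly continuous, it tends to zero.

Now let $t_j\to\infty$, and choose competitors $F^j$ in the definition of $d$ with $|E(t_j)\Delta F^j|\to0$. List the Wulff shapes of each $F^j$ by decreasing radius. The radii sum to at most $CM$, so the shapes after the $N$-th have total area at most $CM^2/N$. After any translations, a diagonal argument gives a subsequence along which the $i$-th shape converges, vanishes or escapes to infinity, for each $i$. Every $L^1_{loc}$ limit is therefore a disjoint union of Wulff shapes. This proves (1).

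For (2), let $C,c$ depend also on $m,M,t_1$, and take $h=h_n\le1$. Let $W(b,r)$ have the area and barycenter of $E_0$, and put $\delta_k=P_\phi(E^h_k)-P_\phi(rW)\in[0,M]$. When $k\ge1$ and $kh\ge t_1$, the {\L}ojasiewicz inequality \eqref{Loj} gives $D_k\ge c\delta_k$. By \eqref{discrete}, $(1+ch)\delta_k\le\delta_{k-1}$ for such $k$. Hence, for all $k\ge0$,
\[
h\sum_{i>k}D_i\le2\delta_k\le Ce^{-ckh}.
\]
So for each large $t$ there is an index $i$ with $ih\in(t,t+2]$ and $D_i\le Ce^{-ct}$. By \eqref{QAT2}, $|E^h_i\Delta W(b,r)|\le Ce^{-ct}$. By \eqref{holder}, $|E^h(t)\Delta E^h_i|\le Ce^{-ct}$. Letting $n\to\infty$, we obtain $|E(t)\Delta W(b,r)|\le Ce^{-ct}$.
\hfill$\Box$

\end{document}
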